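\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\kk}{\mathbf k}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
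\newtheorem{Definition}[Theorem]{Definition}

\begin{document}
\title{Harmonic Filtrations on Parabolic Local Systems\\ and the Enumeration of Exact Spectral Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a compact Riemann surface and let $D\subset X$ be finite and non-empty. We prove a non-abelian Hodge correspondence for parabolic local systems on $(X,D)$ with coefficients in any perfect field. For generic weights, such a local system is stable if and only if it carries a harmonic family of filtrations. This family determines a complex spectral curve with purely imaginary periods. Over a finite field we count the local systems with a given spectral curve. It follows that the point count of the character variety is a generating function for spectral curves with imaginary periods, graded by genus. These curves are therefore enumerated by Macdonald polynomials, in every rank.
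\end{abstract}

\noindent\emph{Key words:} parabolic local systems; spectral curves; non-abelian Hodge theory; Strebel differentials; Macdonald polynomials

\section{Introduction and main results}

\subsection{Overview}
Non-abelian Hodge theory~\cite{Simpson} compares parabolic Higgs bundles, connections, and local systems. Fedorov, Soibelman, and Soibelman~\cite{FSS} found a counterpart of the first comparison at the level of motivic classes. They expressed the classes of both stacks through modified Macdonald polynomials. Another specialization of these polynomials counts local systems with coefficients in a finite field~\cite{HLRV}. That count is obtained from the character table of $\mathrm{GL}_r(\F_q)$, and no Higgs field appears in it.

In this paper we attach a complex spectral curve to every stable parabolic local system with coefficients in $\F_q$, or in any other perfect field. We determine the image of this map and, over $\F_q$, the size of each fiber. Comparison with~\cite{HLRV} then gives the number, with multiplicities, of the spectral curves all of whose periods are purely imaginary.

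\subsection{The three kinds of objects}
Let $X$ be a compact connected Riemann surface of genus $g$, and let $D\subset X$ be finite and non-empty. Fix a \emph{class} $\gamma=(r,r_{\bullet,\bullet})$. It consists of positive integers $r$ and $r_{x,j}$, where $x\in D$ and $1\le j\le l_x$, with $\sum_jr_{x,j}=r$ for each $x$. Set
\[
N:=1+(g-1)r^2+\sum_{x\in D}\sum_{j<j'}r_{x,j}r_{x,j'}.
\]
Fix real \emph{weights} $\xi_{x,1}<\dots<\xi_{x,l_x}$ with $\sum\xi_{x,j}r_{x,j}=0$. We always assume that they are \emph{generic}: $\sum\xi_{x,j}r'_{x,j}\ne0$ whenever the integers $0\le r'_{x,j}\le r_{x,j}$ satisfy $\sum_jr'_{x,j}=r'$ for all $x$, with $0<r'<r$. Generic weights exist exactly when $\gamma$ is indivisible, that is, when $\gcd(r_{x,j})=1$.

\subsubsection{Parabolic local systems}
Let $\kk$ be a field, and let $\mu_{x,j}\in\kk^\times$ satisfy $\prod\mu_{x,j}^{r_{x,j}}=1$. A \emph{parabolic local system} of class $\gamma$ with eigenvalues $\mu$ is a $\kk$-local system $V$ on $X-D$, together with a flag of local subsystems
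\[
V=V_{x,0}\supset V_{x,1}\supset\dots\supset V_{x,l_x}=0
\]
near each $x\in D$. We require $\gr_{x,j}V:=V_{x,j-1}/V_{x,j}$ to have rank $r_{x,j}$ and scalar monodromy $\mu_{x,j}$. A local subsystem $W\subset V$ inherits flags, and we set $\deg_\xi W:=\sum\xi_{x,j}\dim\gr_{x,j}W$. We call $V$ \emph{stable} if $\deg_\xi W<0$ for all $W\ne0,V$.

\subsubsection{Exact spectral curves}
A \emph{spectral curve} $\Sigma$ is given by an equation $\lambda^r+p_1\lambda^{r-1}+\dots+p_r=0$, with $p_i\in H^0(X,\Omega_X(D)^{\otimes i})$, subject to the following condition. In a coordinate $z$ centered at $x\in D$, exactly $r_{x,j}$ of the roots have the form
\begin{equation}\label{eq:roots}
\lambda=(\xi_{x,j}/z+u)\,dz,\qquad u=O(1).
\end{equation}
The characteristic polynomial of a parabolic Higgs bundle with eigenvalues $\xi$, in the sense of~\cite{FSS}, is of this kind. Over a neighborhood of $x$ we view $\Sigma$ as a curve in the $(z,u)$-plane.

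Every spectral curve is reduced and irreducible: the residue theorem, applied to the sum of the roots of a proper factor, would contradict genericity. Let $g(\Sigma)$ be the genus of the normalization.

We call $\Sigma$ \emph{exact} if $\Re\lambda=df$ for a real function $f$ on the normalization minus the poles of $\lambda$. Equivalently, all periods of $\lambda$ are purely imaginary. Such curves are also called Boutroux curves.

\subsubsection{Harmonic filtrations}
A \emph{filtration} on a vector space is a function of the form
\[
\nu\Big(\sum c_ae_a\Big)=\max\{f_a\colon c_a\ne0\},\qquad\nu(0)=-\infty,
\]
where $(e_a)$ is a basis and $f_a\in\R$. We say that $\nu$ is \emph{split} by $(e_a)$ with \emph{values} $f_a$. It \emph{refines} a flag if every member of the flag has the form $\{\nu\le c\}$. A family of filtrations $\nu_y$ on the stalks of a local system is \emph{split} on an open set if one flat basis splits all of them there. Its values are then functions of $y$.

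\begin{Definition}\label{def:harm}
A \emph{harmonic filtration} on a parabolic local system $V$ is a family $(\nu_y)_{y\in X-D}$ such that:
\begin{enumerate}\itemsep=0pt
\item[(i)] $y\mapsto\nu_y(v)$ is locally Lipschitz for every non-zero local flat section $v$;
\item[(ii)] outside a finite set, $\nu$ is locally split and its values are harmonic functions;
\item[(iii)] near $x\in D$ it refines $V_{x,\bullet}$, and the induced filtration on $\gr_{x,j}V$, minus $\xi_{x,j}\log|z|$, extends to a Lipschitz family across $x$.
\end{enumerate}
\end{Definition}

The forms $\lambda_a=2\partial f_a$ are the roots of a spectral curve $\Sigma(\nu)$. Indeed, their symmetric functions extend over the exceptional points by~(i), and (iii) gives~\eqref{eq:roots}. This curve is exact, with $f=f_a$ on the sheet $\lambda_a$.

\begin{Theorem}\label{th:NAH}
Let $\kk$ be perfect. A parabolic local system $V$ admits a harmonic filtration $\nu$ if and only if it is stable. In this case $\nu$ is unique up to an additive constant. Thus every stable $V$ has a well-defined exact spectral curve $\Sigma(V):=\Sigma(\nu)$.
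\end{Theorem}

\subsection{Multiplicities}\label{sect:mult}
Let $\Sigma$ be exact and $x\in X$. Near $x$ write the sheets as $\lambda_a=(\xi_a/z+u_a)\,dz$ with $u_a$ bounded, where $\xi_a=0$ if $x\notin D$. The \emph{height} of a sheet is
\[
c_a:=\lim_{z\to0}\big(f_a-\xi_a\log|z|\big).
\]
A \emph{cluster} over $x$ is the set of all sheets with given $(\xi_a,u_a(0),c_a)$. It is the plane curve germ formed by those branches of $\Sigma$ through one point that have the same height. Let $\iota(\Sigma)$ be the sum of the intersection numbers of all unordered pairs of distinct clusters through a common point.

Let $\pi$ be a cluster with $n$ sheets, $\kappa$ branches, and delta invariant $\delta$. As $z$ goes around a small circle, the points $u_a(z)$, $a\in\pi$, trace a positive braid $\beta$. Let $\Delta^2$ be the full twist, and write $\beta\Delta^2=\sigma_{i_1}\cdots\sigma_{i_m}$. Let $C_\pi(q)$ be the number of sequences $F_0,\dots,F_m=F_0$ of complete flags in $\F_q^n$ such that $F_{k-1}$ and $F_k$ differ exactly in dimension $i_k$. Put
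\[
t:=(q-1)^2/q .
\]
We show in Lemma~\ref{lm:Hecke} that
\begin{equation}\label{eq:mpi}
(q-1)^{\kappa}\,\frac{C_\pi(q)}{|\mathrm{GL}_n(\F_q)|}=q^{\delta}m_\pi(t)
\end{equation}
for a monic polynomial $m_\pi\in\Z_{\ge0}[t]$ of degree $\delta$. For a smooth germ, a node, and a cusp one gets $1$, $t+1$, and $t+2$. The \emph{multiplicity} of $\Sigma$ is $m_\Sigma(t):=\prod_\pi m_\pi(t)$.

\subsection{Explicit formulas}

\begin{Theorem}\label{th:fiber}
Let $\kk=\F_q$ and let $\Sigma$ be an exact spectral curve. For every $\mu$, the number of isomorphism classes of stable parabolic local systems $V$ with $\Sigma(V)=\Sigma$ is
\[
q^N\,t^{g(\Sigma)}\,m_\Sigma(t).
\]
\end{Theorem}

Define $H_\gamma(q)$ as the coefficient of $\prod w_{x,j}^{r_{x,j}}$ in
\begin{equation}\label{eq:HLRV}
t\cdot\Log\Bigg(\sum_{\alpha}\ \prod_{h\in\alpha}\big(q^{a(h)+1/2}-q^{-l(h)-1/2}\big)^{2g-2}\prod_{x\in D}\tilde H_\alpha(w_{x,\bullet};q,q^{-1})\Bigg).
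\end{equation}
Here $\alpha$ runs over partitions, $a(h)$ and $l(h)$ are the arm and the leg of the box $h$, the $\tilde H_\alpha$ are the modified Macdonald polynomials, and $\Log$ is the plethystic logarithm.

\begin{Theorem}\label{th:count}
There are finitely many exact spectral curves, and
\[
\sum_{\Sigma\ \mathrm{exact}}t^{g(\Sigma)}m_\Sigma(t)=H_\gamma(q).
\]
In particular, this sum does not depend on the complex structure of $(X,D)$ or on the generic weights $\xi$.
\end{Theorem}

Thus we can write $H_\gamma=\sum_{i=0}^Nn_i(\gamma)t^i$ with integers $n_i(\gamma)\ge0$.

\begin{Corollary}\label{cor:main}\quad
\begin{enumerate}\itemsep=0pt
\item[$(i)$] Suppose that all clusters of all exact curves are smooth. (This holds if the curves are nodal and the two heights at each node differ.) Then exactly $n_i(\gamma)$ exact curves have genus $i$.
\item[$(ii)$] If $H_\gamma\ne0$, there is exactly one exact curve whose branches through any one point all have the same height.
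\item[$(iii)$] The number of stable parabolic local systems over $\F_q$ is $q^NH_\gamma(q)$, for every $q$ and every $\mu$, generic or not.
\end{enumerate}
\end{Corollary}

For $r=2$, part (ii) is Strebel's theorem~\cite{Strebel} for the quadratic differential $(\lambda_1-\lambda_2)^2$. As an example of the full count, take $g=0$, $r=2$, and $m$ points with two weights each. Then
\[
H_\gamma=t^{-1}\big((1+q)^{m-2}+(1+q^{-1})^{m-2}-2^{m-1}\big).
\]
For $m=4$ this is $t+6$, which counts Strebel's curve and the six nodal fibers of the Hitchin fibration. For $m=5$ it is $t^2+9t+24$.

\subsection{Aftermath}
A filtration is the logarithm of a norm over $\kk$ with the trivial absolute value. Theorem~\ref{th:NAH} is thus an analogue of Simpson's theorem on tame harmonic metrics, and $V\mapsto\Sigma(V)$ plays the role of the Hitchin map. Its image is a finite subset of the complex Hitchin base, and this subset is the same for all finite fields.

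The numbers $n_i(\gamma)$ are regarded in~\cite{CDDP}, up to sign, as Gopakumar--Vafa invariants of a local orbifold curve; see also~\cite{SXY}. By Theorem~\ref{th:count} they count actual curves of genus $i$, selected by the $2i$ real equations $\Re\oint\lambda=0$. For $i=0$ there are no equations, and one obtains a formula of Yau--Zaslow type (cf.~\cite{Beauville}).

We do not treat divisible classes, for which non-reduced spectral curves occur. Also, Theorem~\ref{th:fiber} is a point count; we do not prove its lift to the Grothendieck ring.

\subsection{Other relations with previous work}
The analytic input is the theory of Gromov and Schoen~\cite{GS}. Harmonic maps to buildings with logarithmic growth, and their spectral covers, are studied for representations over local fields in~\cite{JZ,BDDM}. Their role in WKB theory is explained in~\cite{KNPS}. In our setting the monodromy is finite, and the map is non-constant only because of the parabolic weights. The way we use stability follows Simpson's rescaling argument.

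The existence of Boutroux curves was proved in~\cite{Bertola} in the hyperelliptic case and in~\cite{EO} for plane curves. These papers do not count them.

The construction of local systems from rank one data on a smooth spectral or Lagrangian surface is developed in~\cite{GMN,Guillermou,STWZ,Kuwagaki,CN}. Our filtration of morphisms by size in Section~\ref{sect:count} is an elementary version of the action filtration used in sheaf quantization. Here we must allow arbitrary plane singularities and account for every stable local system. Cycles of flags and their relation to link invariants appear in~\cite{STZ}.

When one conjugacy class is regular semisimple, Mellit~\cite{Mellit} decomposed the character variety into products of tori and affine spaces by a combinatorial procedure. Our partition needs no regular class, and it is canonical once the complex structure and the weights are chosen.

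\subsection{Organization of the article}
Section~\ref{sect:prelim} states the results that we quote. In Section~\ref{sect:harm} we prove Theorem~\ref{th:NAH} over finite fields. In Section~\ref{sect:local} we count the local data at a cluster. In Section~\ref{sect:count} we glue these data and prove Theorem~\ref{th:fiber}. The remaining statements are deduced in Section~\ref{sect:end}.

\section{Preliminaries}\label{sect:prelim}

\subsection{Conventions}
The cardinality of a groupoid is $\sum1/|\Aut|$, summed over isomorphism classes. A \emph{thin} set is a closed set of Hausdorff dimension zero. The complement of a thin set in a disc is connected. Almost every line in a given direction avoids the set, and so does almost every line through a given point outside it. Bounded holomorphic functions extend across thin sets.

\subsection{The space of filtrations}\label{sect:building}
Let $B(V)$ be the set of filtrations on $V$. Any two filtrations are split by a common basis. Using such a basis, set
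\[
\tr\nu=\sum\nu(e_a),\qquad\langle\nu,\nu'\rangle=\sum\nu(e_a)\nu'(e_a),\qquad\dist(\nu,\nu')^2=\sum\big(\nu(e_a)-\nu'(e_a)\big)^2,
\]
and $|\nu|^2=\langle\nu,\nu\rangle$. Then $B(V)$ is a complete non-positively curved cone, the vectorial Tits building. It is the product of a line, with coordinate $\tr$, and the set of traceless filtrations. The function $\langle\,\cdot\,,\nu'\rangle$ is Lipschitz, and $\dist$ is equivalent to $\max_{v\ne0}|\nu(v)-\nu'(v)|$.

The filtrations refining a given flag form an open set. Passing to graded pieces identifies it isometrically with an open subset of $\prod_jB(\gr_jV)$. Each of these filtrations is the direct sum of its graded pieces, for any splitting of the flag.

On $\Hom(V,V')$ we use the filtration $\nu(\phi)=\max_{v\ne0}(\nu'(\phi v)-\nu(v))$. In split bases,
\begin{equation}\label{eq:norm}
\nu(\phi)=\max\{f'_b-f_a\colon\phi_{ba}\ne0\}.
\end{equation}
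We have $\nu(\phi\psi)\le\nu(\phi)+\nu(\psi)$. Under the trace pairing, the annihilator of $\{\nu<c\}$ is $\{\nu\le-c\}$.

\subsection{Harmonic maps}
Let $\kk$ be finite. Then $\nu\mapsto(\nu(v))_{v\ne0}$ is a bi-Lipschitz embedding of $B(V)$ as a closed cone in a Euclidean space. After rescaling, every ball in $B(V)$ centered at the vertex is isometric to a ball in the locally finite extended Bruhat--Tits building of $\mathrm{GL}(V\otimes\kk((\varpi)))$.

A map from a Riemann surface to $B(V)$ is \emph{harmonic} if it locally minimizes the energy $E=\int|\nabla\nu|^2$. We use the following results of~\cite{GS}.
\begin{enumerate}\itemsep=0pt
\item[(H1)] On a compact connected surface with non-empty boundary, Lipschitz boundary values have a unique extension of least energy.
\item[(H2)] Harmonic maps are locally Lipschitz. On a compact subset of the interior, the Lipschitz constant is bounded in terms of the $L^2$-norm of $|\nu|$.
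\item[(H3)] The distance between two harmonic maps is subharmonic.
\item[(H4)] (\cite[Theorem~6.4]{GS}) Outside a thin set, a harmonic map locally takes values in one apartment. That is, it is locally split with harmonic values.
\end{enumerate}
By (H1) and (H3), a locally uniform limit of locally uniformly Lipschitz harmonic maps is harmonic. Also, a bounded harmonic map on a punctured disc extends harmonically. Indeed, its distance to the solution of the Dirichlet problem on a smaller disc is bounded, subharmonic, and zero on the boundary.

\subsection{Character varieties}\label{sect:char}
Take semisimple conjugacy classes in $\mathrm{GL}_r(\mathbb C)$ with eigenvalue multiplicities $r_{x,\bullet}$ and generic eigenvalues. All local systems with these local monodromies are irreducible, and their character variety is empty or smooth of dimension $2N$. Hausel, Letellier, and Rodriguez-Villegas~\cite[Theorem~1.2.3 and Section~5]{HLRV} construct a model of it over a finitely generated subring of $\mathbb C$ whose fiber over any $\F_q$-point has $q^NH_\gamma(q)$ rational points. By~\cite{HLRV2} the variety is connected when non-empty. So $q^NH_\gamma(q)$ is either zero or monic of degree $2N$.

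\section{Harmonic filtrations}\label{sect:harm}

\subsection{Local structure}

\begin{Lemma}\label{lm:split}
Let $\nu$ be a Lipschitz map from a disc centered at $0$ to $B(V)$, locally split with harmonic values outside a thin set $S$. Assume that the gradients $2\partial f_a/\partial z$ have only finitely many limit points as $z\to0$. Then there is a decomposition $V=\bigoplus V_{c,u}$ such that $\nu=\bigoplus\nu|_{V_{c,u}}$ near $0$. Outside $S$ each summand is locally split, its values tend to $c$, and their gradients tend to $u$.
\end{Lemma}

\begin{proof}
Near $0$ the filtration $\nu_z$ refines the flag of $\nu_0$. By Section~\ref{sect:building} we may pass to a graded piece and assume that $\nu_0$ has a single value $c$.

Let $u_1,\dots,u_m$ be the limit points of the gradients. After rotating $z$, we have $\Re u_{p+1}-\Re u_p>10\eta$ for some $\eta>0$. Shrink the disc so that every gradient is within $\eta$ of some $u_p$, and call $p$ the \emph{type} of the corresponding value. The number $n_p$ of values of type $p$ is constant outside $S$. Integrating along segments that avoid $S$ and end arbitrarily close to $0$, we find that a value of type $p$ satisfies
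\[
|f_a(z)-c-\Re(u_pz)|\le\eta|z|.
\]

Fix a small $R>0$. Near $z=R$ the values are strictly ordered by type. The vectors whose value has type at most $p$ therefore form, together with zero, a fixed subspace $F_p$ of dimension $n_1+\dots+n_p$. Near $z=-R$ the order is reversed, and the vectors whose value has type at least $p$ give a fixed subspace $G_p$ of dimension $n_p+\dots+n_m$.

Take a horizontal segment that avoids $S$ and joins these two neighborhoods. Along it, $\nu_z(v)$ is locally a maximum of some of the $f_a$, so its slope can only jump upwards. Hence the type of $\nu_z(v)$ is non-decreasing. This gives $F_p\cap G_{p+1}=0$, so that $V=\bigoplus V_p$ with $V_p=F_p\cap G_p$. It also shows that non-zero vectors of $V_p$ have type $p$ along the whole segment.

At a point of the segment where values of different types are distinct, non-zero vectors from different $V_p$ have different values. So $\nu_z=\bigoplus\nu_z|_{V_p}$ there. Such points are dense in a neighborhood of $0$, and the equality extends by continuity.

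Finally, let $(e_a)$ split $\nu$ on an open set, with $f_a$ of type $p$. The projection of $e_a$ to $V_p$ has value $f_a$ on a dense set, hence everywhere. The matrix of these projections has no diagonal blocks other than identity blocks and is block triangular at a general point, so they again form a basis splitting $\nu$.
\end{proof}

\subsection{Stability and uniqueness}
In this subsection $\kk$ is any field.

\begin{Proposition}\label{pr:unique}
If $V$ has a harmonic filtration $\nu$, then $V$ is stable and $\nu$ is unique up to an additive constant.
\end{Proposition}

\begin{proof}
Let $W\ne0,V$ be a local subsystem. Where $\nu$ is split, $\tr(\nu|_W)$ is the maximum of the sums $\sum_{a\in I}f_a$ over the non-zero Pl\"ucker coordinates $I$ of $W$. Being continuous, it is subharmonic on $X-D$. Near $x\in D$ it equals $\big(\sum_j\xi_{x,j}\dim\gr_{x,j}W\big)\log|z|+O(1)$. Its Laplacian on $X$ has total mass zero, so $\deg_\xi W\le0$. The inequality is strict by genericity.

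Let $\nu'$ be another harmonic filtration, and set $s(y)=\max_v(\nu'_y(v)-\nu_y(v))$. This function is bounded, and by~\eqref{eq:norm} it is subharmonic outside a finite set. So it is constant. On some open set it equals one of the $f'_b-f_a$. Thus the two irreducible spectral curves share a sheet and coincide, and $f'=f+s$. Now $\nu'-s\le\nu$ and the two sides have the same trace, so they are equal.
\end{proof}

\subsection{Existence}

\begin{Proposition}\label{pr:exist}
If $\kk$ is finite, every stable $V$ has a harmonic filtration.
\end{Proposition}

\begin{proof}
The monodromy group is finite. We view families of filtrations as equivariant maps from a finite Galois cover to $B(\kk^r)$. By uniqueness, the solutions in (H1) are equivariant.

\emph{Step 1: approximation.} Choose disjoint coordinate discs $|z|<3$ around the points of $D$, and write $z=e^{-s+i\theta}$. Let $\rho_x$ be the filtration equal to $-\xi_{x,j}$ on $V_{x,j-1}-V_{x,j}$. For $T\ge0$ let $X_T$ be the complement of the discs $s>T$. Define $\nu^{\rm ref}$ to be $0$ on $X_0$ and $s\rho_x$ on the unit disc at $x$.

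Let $\nu^T$ be the map of least energy on $X_T$ that agrees with $\nu^{\rm ref}$ on the boundary. Along each ray,
\[
\int_0^T|\partial_s\nu^T|^2ds\ge\frac1T\dist\big(\nu^T(e^{i\theta}),T\rho_x\big)^2\ge T|\rho_x|^2-2\langle\nu^T(e^{i\theta}),\rho_x\rangle.
\]
Since $E(\nu^T)\le E(\nu^{\rm ref})=2\pi T\sum|\rho_x|^2$, we obtain
\begin{equation}\label{eq:energy}
E(\nu^T|_{X_0})\le2L(\nu^T),\qquad\text{where}\quad L(\nu):=\sum_{x\in D}\int_0^{2\pi}\langle\nu(e^{i\theta}),\rho_x\rangle\,d\theta.
\end{equation}
Because $\sum_x\tr\rho_x=0$, there is a harmonic function $G$ on $X-D$ equal to $s\tr\rho_x+O(1)$ near each $x$. By the maximum principle, $\tr\nu^T-G$ is bounded uniformly in $T$.

\emph{Step 2: the $W^{1,2}(X_0)$-norms $M_T$ of $\nu^T$ are bounded.} Suppose that $M_T\to\infty$ along a subsequence. The trace inequality gives $L(\nu^T)=O(M_T)$. By~\eqref{eq:energy}, the energy of $\nu^T/M_T$ on $X_0$ tends to zero. By Rellich's theorem, a subsequence converges in $W^{1,2}$ to a locally constant family $\eta\ne0$. It satisfies $\tr\eta=0$ and, by~\eqref{eq:energy}, $L(\eta)\ge0$.

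Thus $\eta$ is given by local subsystems $0\ne W_1\subsetneq\dots\subsetneq W_m=V$ and values $c_1<\dots<c_m$, with $m\ge2$. Summation by parts and stability give
\[
L(\eta)=2\pi\sum_{i<m}(c_{i+1}-c_i)\deg_\xi W_i<0,
\]
a contradiction.

\emph{Step 3: the limit.} By Step~2 and (H2), the maps $\nu^T$ are uniformly bounded outside the discs $|z|<2$. On the annulus $e^{-T}\le|z|\le2$ the map $(s+\log2)\rho_x$ is harmonic. Its distance to $\nu^T$ is uniformly bounded on both boundary circles, hence on the annulus by (H3). By (H2) and the Arzel\`a--Ascoli theorem, a subsequence converges to a harmonic map $\nu$ on $X-D$ with $\dist(\nu,\nu^{\rm ref})$ bounded.

Near $x\in D$ this bound forces $\nu$ to refine $V_{x,\bullet}$. So the graded pieces of $\nu$ are harmonic. The $j$-th piece minus $\xi_{x,j}\log|z|$ is harmonic and bounded. It is single-valued because the monodromy on $\gr_{x,j}V$ is scalar. Hence it extends harmonically across $x$. This proves (i) and (iii) of Definition~\ref{def:harm}.

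By (H4), $\nu$ is locally split outside a thin set. The symmetric functions of the forms $2\partial f_a$ are locally bounded, so they extend to $X-D$. By~(iii) they define a spectral curve. This curve is reduced, so its roots are distinct outside a finite set. Where they are distinct, Lemma~\ref{lm:split} decomposes $\nu$ into summands of rank one. Each summand is a Lipschitz function that is harmonic outside a thin set, hence harmonic. This proves~(ii).
\end{proof}

\section{Local models}\label{sect:local}
Let $\kk=\F_q$, and fix an exact curve $\Sigma$ together with the function $f$. Let $\pi$ be a cluster over $x$, with $n$, $\kappa$, $\delta$, $\beta$ as in Section~\ref{sect:mult}. The differences $u_a-u_b$ vanish at $z=0$, so their arguments increase along small circles. Thus $\beta$ is positive, of length
\[
d=\sum_{a\ne b}\ord_z(u_a-u_b)=2\delta+n-\kappa .
\]
The last equality is the usual formula for the order of the discriminant of a plane curve germ.

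\begin{Lemma}\label{lm:Hecke}
Formula~\eqref{eq:mpi} holds with $m_\pi\in\Z_{\ge0}[t]$ monic of degree $\delta$.
\end{Lemma}

\begin{proof}
Let $T_w$ be the standard Hecke operators on functions on the flag variety. The number $C_\pi(q)$ is the trace of the image of $\beta\Delta^2$ in the Hecke algebra. So it is the number of flags times the coefficient of $T_1$ in this image.

Put $T'_w=q^{-\ell(w)/2}T_w$ and $\tau=q^{1/2}-q^{-1/2}$, so that $\tau^2=t$. Then $T'_wT'_{s_i}$ equals $T'_{ws_i}$ or $T'_{ws_i}+\tau T'_w$. Hence the coefficient of $T'_1$ in the product of the $T'_{s_i}$ along the word $\beta\Delta^2$ is a sum of terms $\tau^{|J|}$. Here $J$ runs over certain sets of letters whose deletion leaves a word with trivial permutation. For each such $J$ the permutation of $\beta$ is a product of $|J|$ transpositions. So $|J|-(n-\kappa)$ is even and non-negative.

The order of $\mathrm{GL}_n(\F_q)$ is $q^{n(n-1)/2}(q-1)^n$ times the number of flags. Therefore the left side of~\eqref{eq:mpi} equals
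\[
(q-1)^{\kappa-n}q^{d/2}\sum_J\tau^{|J|}=q^\delta\sum_Jt^{(|J|-n+\kappa)/2}.
\]

To find the leading term, use the group action to fix a pair of opposite flags $F^+,F^-$. Then $C_\pi(q)/|\mathrm{GL}_n(\F_q)|$ is $(q-1)^{-n}$ times the number of galleries of type $\beta$ that start at $F^+$ and end opposite to $F^-$. There are $q^d$ galleries in all. At least $(q-1)^d$ of them stay opposite to $F^-$ throughout. So the left side of~\eqref{eq:mpi} is asymptotic to $q^{2\delta}$.
\end{proof}

\begin{Definition}
A \emph{local model} for $\pi$ is an $n$-dimensional vector space $V_\pi$ with a family of filtrations on a small punctured disc at $x$, locally split with values $f_a-\xi_a\log|z|$, $a\in\pi$.
\end{Definition}

Such a family extends to a Lipschitz family across $x$.

\begin{Proposition}\label{pr:local}
The groupoid of local models for $\pi$ has cardinality $(q-1)^{-\kappa}q^\delta m_\pi(t)$.
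\end{Proposition}

\begin{proof}
Put $Q_a=\int_0^z(u_a-u_a(0))\,dz$. All sheets of $\pi$ have the same height, so $f_a-f_b=\Re(Q_a-Q_b)$. For $a\ne b$ the difference $Q_a-Q_b$ is a Puiseux series with leading term $cz^e$, where $e>1$. The sets $f_a=f_b$ therefore cut a small punctured disc into finitely many sectors, along disjoint arcs transverse to the circles. Crossing the $k$-th arc reverses the order within some blocks of consecutive values. Call this permutation $w_k$.

A local model is the same as a complete flag in each sector, with relative position $w_k$ across the $k$-th arc. Hence the number of local models on $\F_q^n$ is the trace of $\prod_kT_{w_k}$. All differences $Q_a-Q_b$ turn counterclockwise, so this product is the image of the braid traced by the points $Q_a$.

The leading terms of $Q_a-Q_b$ and of $z(u_a-u_b)$ differ by a positive factor. Linear interpolation thus identifies this braid with the one traced by the points $zu_a(z)$, which is $\beta\Delta^2$. So the trace is $C_\pi(q)$, and the claim follows from~\eqref{eq:mpi}.
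\end{proof}

\section{Local systems with a given spectral curve}\label{sect:count}
We keep $\kk=\F_q$, $\Sigma$, and $f$. Let $Z\supset D$ be a finite set outside of which the roots $\lambda_a$ are distinct, and let $\Sigma^\circ\to X-Z$ be the corresponding covering. A \emph{filtered local system} will mean a local system with a continuous family of filtrations that is locally split outside $Z$, with values $f_a$. A \emph{morphism} is a flat map $\phi$ with $\nu_y(\phi)\le0$ for all $y$.

\subsection{A maximum principle}

\begin{Lemma}\label{lm:max}
Let $V$ and $V'$ carry continuous families of filtrations on a small disc. Suppose that away from the center they are locally split, with values among the $f_a-\xi\log|z|$ for one fixed $\xi$. If $\phi\colon V\to V'$ is a non-zero linear map and $\nu_y(\phi)$ has a local maximum, then this maximum is $0$.
\end{Lemma}

\begin{proof}
By~\eqref{eq:norm} and continuity, $\nu_y(\phi)$ is subharmonic. So it is constant near the maximum. On a smaller open set it equals some $f_b-f_a$, which is constant only if $a=b$.
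\end{proof}

\subsection{Two stacks on $X$}
Choose small disjoint closed discs $U_x$, $x\in D$, containing no other point of $Z$. We require the following whenever $\xi_b>\xi_a$: on $U_x-x$ the function $f_b-f_a$ is negative and has positive radial derivative. Let $K_{x,j}$ be a rank one local system on $U_x-x$ with monodromy $\mu_{x,j}$.

Define a stack $\cH$ of linear categories on the topological space $X$. An object consists of the following data, restricted to a given open set:
\begin{itemize}\itemsep=0pt
\item a filtered local system $V$ outside the interiors of the discs $U_x$;
\item for each $x$ and $j$, a local system $V_j$ on $U_x$, filtered with values $f_a-\xi_{x,j}\log|z|$, where $a$ runs over the sheets with $\xi_a=\xi_{x,j}$;
\item filtered isomorphisms $\gr_{x,j}V\simeq V_j\otimes K_{x,j}$ along $\partial U_x$, where $K_{x,j}$ has value $\xi_{x,j}\log|z|$.
\end{itemize}
Data along $\partial U_x$ are understood as germs, and the flag $V_{x,\bullet}$ there is determined by the filtration. Thus a morphism has matrix entries with $\xi_b\ge\xi_a$ at points of $\partial U_x$, and only those with $\xi_b=\xi_a$ survive inside $U_x$. At interior points of $U_x$ we compute $\nu_y(\phi)$ on $\bigoplus V_j$.

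A local system with a flag near $\partial U_x$ extends uniquely to $U_x-x$, and a filtration refining the flag is determined by its graded pieces. Hence global objects of $\cH$ are the same as parabolic local systems with a harmonic filtration whose values are the $f_a$.

The second stack $\cM$ classifies the following data:
\begin{itemize}\itemsep=0pt
\item a rank one local system $\cL$ on $\Sigma^\circ$;
\item a local model $V_\pi$ for each cluster $\pi$ over $Z$;
\item an isomorphism $\cL\simeq\gr V_\pi\otimes K_\pi$ on the punctured branches of each $\pi$.
\end{itemize}
Here $K_\pi$ is the appropriate $K_{x,j}$ over $D$, and it is trivial over $Z-D$.

To define $\gr$, note that a morphism can have a non-zero entry $\phi_{ba}$ with $b\ne a$ only if $f_b\le f_a$ on a neighborhood. Then $f_b<f_a$, by the maximum principle. So morphisms are triangular, and their diagonal entries glue the lines $\kk e_a$ into a rank one local system $\gr V$ on $\Sigma^\circ$.

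For $\epsilon\ge0$ let $\Hom_{<-\epsilon}$ be the sheaf of morphisms in $\cH$ that satisfy $\nu_y(\phi)<-\epsilon$ at every point. These sheaves form nilpotent ideals. Let $\cH_\epsilon$ be the stack associated with the quotient of $\cH$ by $\Hom_{<-\epsilon}$. All the differences $f_b-f_a$ that occur in $\cH$ are bounded, so $\cH_\epsilon=\cH$ for large $\epsilon$.

\begin{Lemma}\label{lm:H0}
We have $\cH_0\simeq\cM$.
\end{Lemma}

\begin{proof}
Outside $Z$, the functor $\gr$ is locally surjective on objects and morphisms, and its kernel is $\Hom_{<0}$.

At $x\in Z$, pass to the graded pieces of $\nu_x$ (on each $V_j$, if $x\in D$) and apply Lemma~\ref{lm:split}. This produces a local model for every cluster over $x$, and the object is locally their direct sum. A non-zero morphism between distinct clusters with the same $\xi$ and the same height would have $\nu_y(\phi)\le0=\nu_x(\phi)$. Then $\nu_y(\phi)$ would be constant, which is impossible because the two clusters have no common sheet. So the decomposition of each graded piece is functorial, and we obtain a functor $\cH\to\cM$. On stalks at $x$ it is surjective on objects and morphisms, and it kills exactly the morphisms with $\nu_x(\phi)<0$.
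\end{proof}

From now on $\cM(X)$ and $\cH_\epsilon(X)$ denote the groupoids of global objects.

\begin{Lemma}\label{lm:M}
The cardinality of $\cM(X)$ is $(q-1)^{2g(\Sigma)-1}\prod_\pi q^{\delta_\pi}m_\pi(t)$.
\end{Lemma}

\begin{proof}
Fix the local models. The connected surface $\Sigma^\circ$ has $\sum\kappa_\pi$ punctures, and $\cL$ is prescribed near each of them. If the product of the prescribed monodromies is $1$, then the choices of $\cL$, with its identifications, form a torsor under $H^1_c(\Sigma^\circ,\kk^\times)$. This group has order $(q-1)^{2g(\Sigma)+\sum\kappa_\pi-1}$.

We check that the product is always $1$. Triangularity identifies $\det V_\pi$ with the determinant of the direct image of $\gr V_\pi$. The former has trivial monodromy. Hence the product of the monodromies of $\gr V_\pi$ over the branches is the sign $(-1)^{n_\pi-\kappa_\pi}$ of the permutation of the sheets. The total product is therefore $(-1)^{\sum(n_\pi-\kappa_\pi)}\prod\mu_{x,j}^{r_{x,j}}$. The exponent is even by the Riemann--Hurwitz formula.

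It remains to apply Proposition~\ref{pr:local}.
\end{proof}

\subsection{Obstruction theory}
Let $\epsilon>0$. The kernel of $\cH_{2\epsilon}\to\cH_\epsilon$ is an ideal of square zero. Fix an object of $\cH_\epsilon(X)$. The sheaves
\[
\cI=\End_{<-\epsilon}/\End_{<-2\epsilon}
\]
of its local lifts glue to a constructible sheaf of $\kk$-vector spaces on $X$. The lifts to $\cH_{2\epsilon}$ form a gerbe banded by $\cI$. By~\cite[Chapter~IV]{Giraud}, a global lift exists if $H^2(X,\cI)=0$. In that case the isomorphism classes of lifts form a torsor under $H^1(X,\cI)$, and the automorphism group of each lift is $H^0(X,\cI)$.

Define
\[
\iota_\epsilon:=\sum_{x\in Z}\ \sum_{(a,b)}\ord_z(u_b-u_a),
\]
where $(a,b)$ runs over the pairs of sheets at $x$ with $\xi_a=\xi_b$ and $-2\epsilon\le c_b-c_a<-\epsilon$.

\begin{Proposition}\label{pr:coh}
We have $H^0(X,\cI)=H^2(X,\cI)=0$ and $\dim H^1(X,\cI)=\iota_\epsilon$.
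\end{Proposition}

\begin{proof}
\emph{Degree zero.} Let $\phi$ be a non-zero global section. On its compact support, $\nu_y(\phi)$ is well defined and upper semicontinuous, with values in $[-2\epsilon,-\epsilon)$. Let it be maximal at $y_0$. A local lift of $\phi$ has value below $-2\epsilon$ off the support, so it has a negative local maximum at $y_0$.

If $y_0$ is on no circle $\partial U_x$, this contradicts Lemma~\ref{lm:max}. If $y_0\in\partial U_x$, take an entry $\phi_{ba}$ that realizes the maximum. If $\xi_b=\xi_a$, the entry is defined on a full neighborhood of $y_0$, and Lemma~\ref{lm:max} applies to it. If $\xi_b>\xi_a$, then $f_b-f_a$ increases as $y$ leaves $U_x$, which is again a contradiction.

\emph{Degree two.} By Verdier duality, $H^2(X,\cI)$ is dual to $\Hom(\cI,\kk_X)$. Suppose that $\ell\colon\cI\to\kk_X$ is non-zero, and put
\[
c_0:=\inf\{\nu_y(\phi)\colon y\in X,\ \phi\in(\End_{<-\epsilon})_y,\ \ell(\phi)\ne0\}\in[-2\epsilon,-\epsilon).
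\]
Take a minimizing sequence $(y_i,\phi_i)$ with $y_i\to y_0$, and fix a local lift of our object near $y_0$. Since $\kk$ is finite, we may assume that $\phi_i=\phi$ does not depend on $i$. Then $\nu_{y_0}(\phi)=c_0$, so $\phi$ is a section near $y_0$, and $\ell(\phi)\ne0$ there.

If $y_0\in\partial U_x$, the entries of $\phi$ with $\xi_b>\xi_a$ vanish inside $U_x$, so $\ell$ kills them. In every case we may therefore assume that $\phi$ is an endomorphism of one filtered vector space $W$, defined on a full neighborhood of $y_0$. Here $W$ is either $V$ or some $V_j$.

Near $y_0$ write $W=\bigoplus W_c$ according to the values of $\nu_{y_0}$. By minimality, $\ell$ is non-zero on some block $\Hom(W_c,W_{c+c_0})$. All elements of this block are sections near $y_0$. On it we have $\ell=\tr(\psi\,\cdot\,)$ for some non-zero $\psi\colon W_{c+c_0}\to W_c$.

For $y$ near $y_0$, minimality says that $\psi$ annihilates every element of the block with $\nu_y<c_0$. Thus $\nu_y(\psi)\le-c_0=\nu_{y_0}(\psi)$. This is a positive local maximum, contradicting Lemma~\ref{lm:max}.

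\emph{The Euler characteristic.} Let $Y\to X$ be the compact, possibly disconnected, Riemann surface whose points over $X-Z$ are the ordered pairs $(a,b)$ of distinct sheets. The function $h=f_b-f_a$ on $Y$ is harmonic apart from logarithmic poles, and it is non-constant on each component. Let $A=\{-2\epsilon\le h<-\epsilon\}$, and let $e_p$ be the ramification index at $p\in Y$.

The dimension of $\cI_y$ is the sum of the $e_p$ over the points $p\in A$ above $y$, with one exception: the pairs with $\xi_b>\xi_a$ are omitted over the interiors of the $U_x$. The omitted part of $A$ meets each ray in a half-open interval or not at all. So its compactly supported Euler characteristic $\chi_c$ is zero. Hence
\[
\chi(X,\cI)=\chi_c(A)+\sum_{p\in A}(e_p-1).
\]

When $c$ passes the level of a zero of $\partial h$ of order $k$, the Euler characteristic of the open surface $\{h<c\}$ drops by $k$. Thus $\chi_c(A)=-\sum_{p\in A}\ord_p(\lambda_b-\lambda_a)$. At such points $\xi_a=\xi_b$, and
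\[
\ord_p(\lambda_b-\lambda_a)=e_p-1+e_p\ord_z(u_b-u_a).
\]
The point $p$ accounts for $e_p$ pairs of sheets, so $\chi(X,\cI)=-\iota_\epsilon$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:fiber}}
By Proposition~\ref{pr:coh}, every fiber of $\cH_{2\epsilon}(X)\to\cH_\epsilon(X)$ is a set with $q^{\iota_\epsilon}$ elements. For small $\epsilon$ we have $\iota_\epsilon=0$, and this functor is an equivalence.

On stalks, $\Hom_{<0}$ is the union of the $\Hom_{<-\epsilon}$. So $\cH_0$ is the filtered colimit of the stacks $\cH_{2^k}$ as $k\to-\infty$. Since $X$ is compact, global objects and morphisms are given by gluing data on finite covers. After shrinking the cover, these data are defined at some finite $k$. Hence $\cH_{2^k}(X)\simeq\cH_0(X)=\cM(X)$ for $k\ll0$.

For $k\gg0$ we have $\cH_{2^k}=\cH$. The intersection number of two clusters is the sum of $\ord_z(u_a-u_b)$ over their sheets, so $\sum_{k\in\Z}\iota_{2^k}=\iota(\Sigma)$. Lemma~\ref{lm:M} now gives
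\begin{equation}\label{eq:card}
|\cH(X)|=(q-1)^{2g(\Sigma)-1}\,q^{\iota(\Sigma)+\sum\delta_\pi}\,m_\Sigma(t).
\end{equation}

The degree of the discriminant and the Riemann--Hurwitz formula give
\begin{gather*}
\sum_\pi d_\pi+2\iota(\Sigma)=r(r-1)(2g-2)+2\sum_{x}\sum_{j<j'}r_{x,j}r_{x,j'},\\
2g(\Sigma)-2=r(2g-2)+\sum_\pi(n_\pi-\kappa_\pi).
\end{gather*}
Adding these and using $d_\pi=2\delta_\pi+n_\pi-\kappa_\pi$, we get
\begin{equation}\label{eq:genus}
g(\Sigma)+\iota(\Sigma)+\sum_\pi\delta_\pi=N.
\end{equation}

By Propositions~\ref{pr:unique} and~\ref{pr:exist}, $\cH(X)$ is the groupoid of stable $V$ with $\Sigma(V)=\Sigma$. The endomorphisms of a stable $V$ form a finite division algebra, hence a field. Its degree over $\kk$ divides every $r_{x,j}$, so it equals $\kk$. The number of isomorphism classes is therefore $(q-1)|\cH(X)|$. By~\eqref{eq:card} and~\eqref{eq:genus}, this is $q^Nt^{g(\Sigma)}m_\Sigma(t)$.\qed

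\section{Enumeration of exact curves and other coefficient fields}\label{sect:end}

\subsection{Proof of Theorem~\ref{th:count} and Corollary~\ref{cor:main}}
Take $q=2$ and all $\mu_{x,j}=1$. There are finitely many parabolic local systems, and by Theorem~\ref{th:fiber} each exact curve is the spectral curve of at least one of them. So there are finitely many exact curves.

By Proposition~\ref{pr:exist} and Theorem~\ref{th:fiber}, for every $q$ and $\mu$ the number of stable parabolic local systems is
\[
q^N\sum_\Sigma t^{g(\Sigma)}m_\Sigma(t).
\]
Now let $\mu$ come from a finite field point of the model in Section~\ref{sect:char}. Then the flags are determined by the monodromies, and all the local systems are absolutely irreducible. The number above is therefore $q^NH_\gamma(q)$. This holds for infinitely many $q$, so the two Laurent polynomials coincide. This proves Theorem~\ref{th:count} and parts (i) and (iii) of Corollary~\ref{cor:main}.

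By~\eqref{eq:genus}, the polynomial $t^{g(\Sigma)}m_\Sigma(t)$ is monic of degree $N-\iota(\Sigma)$. So $n_N(\gamma)$ is the number of exact curves with $\iota(\Sigma)=0$. By Section~\ref{sect:char}, it equals $1$ if $H_\gamma\ne0$. This is part~(ii).\qed

\subsection{Proof of Theorem~\ref{th:NAH}}
Only existence over infinite perfect fields remains. For each of the finitely many exact curves, fix $f$. The locus where two of the values $f_a$ coincide is semianalytic. Choose a finite triangulation of $X$ compatible with this locus and with $Z$.

A harmonic filtration with values $f_a$ is the same as a complete flat flag on each open triangle, subject to two conditions. Across each edge, the relative position of the flags is the permutation that reorders the values. In the triangles at $x\in D$, the flags refine $V_{x,\bullet}$. The Lipschitz conditions at the vertices are automatic because the functions $u_a$ are bounded.

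Consequently, the assertion that every stable parabolic local system of class $\gamma$ has a harmonic filtration is a first-order sentence about $\kk$. By Proposition~\ref{pr:exist} it holds for $\overline\F_p$ for every prime $p$. By the Lefschetz principle it holds for all algebraically closed fields.

Let $V$ be stable over a perfect field $\kk$. It remains stable over $\overline\kk$, because the maximal destabilizing subsystem would be Galois invariant and the weights are generic. By Proposition~\ref{pr:unique}, the harmonic filtration over $\overline\kk$ with given values is Galois invariant. So its flags are defined over $\kk$.\qed

\end{document}
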